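\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[]{Analytic torus diffeomorphism with a rotation segment without rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a diffeomorphism of the two-dimensional torus, isotopic to the identity and given by trigonometric polynomials, whose rotation set is a nondegenerate segment of irrational slope containing no rational points. Thus the Franks--Misiurewicz conjecture fails for real-analytic maps. Moreover, the average velocities of a generic orbit accumulate on the entire segment.
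\end{abstract}

\maketitle

\section{Introduction and the main results}\label{sec:intro}

The rotation set of a torus homeomorphism isotopic to the identity collects the average velocities of long pieces of orbits. It is compact and convex (see \cite{MZ}), and a basic problem is to decide which convex sets occur. Franks and Misiurewicz \cite{FM} described the rotation sets of toral flows and conjectured that homeomorphisms produce no new segments: a nondegenerate rotation segment should either have rational slope and contain rational points, or have irrational slope and a rational endpoint. Some segments were excluded in \cite{Kwapisz}, and Le Calvez and Tal \cite{LCT} proved that a rational point on a rotation segment of irrational slope must be an endpoint. For results on rational slopes, see \cite{KPS}, \cite{Kocsard}, \cite{PS}. In 2014, Avila presented a minimal $C^\infty$ diffeomorphism whose rotation set is a segment of irrational slope with no rational points. We know this counterexample only from the accounts in \cite{KPS}, \cite{Kocsard}, \cite{PS}, and we are not aware of a published proof.

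One could still hope that the conjecture holds for real-analytic maps, which cannot be modified locally. To our knowledge, this has been open. The purpose of this note is to show that the conjecture fails even for maps given by trigonometric polynomials.

Our strategy comes from the work of Bakhtin and Li \cite{BL} on stationary random vector fields. They start with the arrow field on $\Z^2$ of Chaika and Krishnan \cite{CK}, whose walks are caught in longer and longer corridors of two extreme directions, and lift it to a smooth system whose trajectories inherit the corridors. We do the same with a quasi-periodic arrow field. It is driven by a double rotation in the sense of \cite{SIA}, and it is a variant of the non-uniquely ergodic interval translation maps of Bruin and Troubetzkoy \cite{BT}.

The lifting is where a new argument is needed. In \cite{BL}, each arrow is replaced by one of two fixed tiles. On a torus, the tile has to depend continuously on the phase, so there is a zone of phases where it imitates neither arrow, and the long corridors depend on details much finer than this zone. We show that the contraction and expansion accumulated along the corridors of one scale sharpen the choice between the corridors of the next scale. No correction of the map is ever made, and this is why it can be analytic. Inductive control of nearly critical passages by strong hyperbolicity is familiar from quasi-periodically forced systems, see \cite{Young}, \cite{Bjerklov}, \cite{Jager}.

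\medskip

We now state the results. For a lift $G:\R^2\to\R^2$ of a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the identity, the rotation set $\rho(G)$ consists of all limits of sequences $(G^{n_i}(z_i)-z_i)/n_i$ with $z_i\in\R^2$ and $n_i\to\infty$. We consider maps of the form
\begin{equation}\label{eq:G}
G(z)=z+(0,b)+\varphi(z)\,(1,\gamma),\qquad z=(x,y)\in\R^2,
\end{equation}
where $\gamma,b\in\R$ and $\varphi\in C^1(\T^2)$ satisfies
\begin{equation}\label{eq:diffeo}
1+\partial_x\varphi+\gamma\,\partial_y\varphi>0.
\end{equation}
Such a map permutes the lines of slope $\gamma$ and is increasing along each of them. It is a lift of a diffeomorphism isotopic to the identity, which is real-analytic if $\varphi$ is.

\begin{theorem}\label{th:main}
There are numbers $\gamma,b$ such that $1,\gamma,b$ are linearly independent over~$\Q$, numbers $v_-\le 10^{-4}$ and $v_+\ge 9/10$, and a trigonometric polynomial $\varphi$ satisfying~\eqref{eq:diffeo} such that the map \eqref{eq:G} has rotation set
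\begin{equation}\label{eq:segment}
\rho(G)=\{(v,\gamma v+b):\ v_-\le v\le v_+\}.
\end{equation}
\end{theorem}

The line containing this segment has irrational slope and misses $\Q^2$. In particular, the diffeomorphism has no periodic points. The condition $\gamma\neq0$ is essential: for $\gamma=0$ and irrational $b$, the map is a skew product over a rotation and has a single rotation vector, see \cite{Herman}.

The whole segment is also seen along individual orbits, as in the example of~\cite{BL}.

\begin{theorem}\label{th:orbits}
The map in Theorem~\ref{th:main} can be chosen so that, for a dense $G_\delta$ set of points $z\in\R^2$, the set of partial limits of $(G^n(z)-z)/n$ coincides with $\rho(G)$.
\end{theorem}

The numbers $\gamma,b,v_\pm$ come from an explicit recursion and do not depend on $\varphi$. We prove that every continuous one-parameter family of functions $\varphi$ that is $C^1$-close to the explicit family \eqref{eq:model} has a member for which the conclusions of both theorems hold. We do not claim that our map is minimal or area-preserving, and we do not address segments of rational slope.

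The plan is the following. In Section~\ref{sec:arrows}, we describe the arrow field and fix $\gamma$ and~$b$. In Section~\ref{sec:lift}, we say what it means for a map to imitate the corridors of level $k$, and we construct maps that do so for $k=0$. The passage from one level to the next is carried out in Section~\ref{sec:step}, and the theorems are proved in Section~\ref{sec:proofs}. Elementary derivative estimates are collected in Section~\ref{sec:appendix}.

\section{A quasi-periodic arrow field on $\Z^2$}\label{sec:arrows}

We begin with an informal picture, which motivates the definitions but is not used in the proofs. Given a phase $\sigma$ and an arc $J\subset\R/\Z$, put the arrow $(0,1)$ at the site $(p,n)\in\Z^2$ if $\sigma+\gamma p+bn\in J$, and the arrow $(1,1)$ otherwise. A piece of a walk is recorded by a vector $e=(p,q,n)\in\Z^3$, where $p$ is the displacement, $n$ is the duration, and $q$ counts the turns of the phase. We write
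\[
p(e)=p,\qquad |e|=n,\qquad v(e)=p/n,\qquad s(e)=\gamma p-q+bn,
\]
so that $s(e)$ is the change of phase.

Suppose that the phase lives on a circle of length $\Lambda=s(C)$ and that the walk makes a slow move $A$ in a window $J=[L,R]$ and a fast move $W$ outside it. Suppose also that $d=s(A)>0$ is tiny and that $\omega=-s(W)$ is close to both $R-L$ and $8md$. A walk starting in the middle of $J$ follows a slow corridor of about $4m$ moves $A$, leaves $J$, and is thrown by $W$ to the vicinity of $L$. If it falls into $J$ again, the slow corridor continues. Otherwise it follows a fast corridor of moves $W$ all around the circle. These two outcomes are the slow and the fast move of the next level. The first one occurs for initial phases in a new window of length $R-L+d-\omega$.

Accordingly, let $m_k=10^{2k+4}$ and $N_k=80m_k$ for $k\ge0$, and define
\begin{gather}
A_0=(0,0,1),\qquad W_0=(1,0,1),\qquad C_0=(0,-1,0),\notag\\
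A_{k+1}=8m_kA_k+W_k,\qquad W_{k+1}=6m_kA_k+N_kW_k+C_k,\qquad C_{k+1}=A_k.\label{eq:rec}
\end{gather}
The recursion has determinant $1$, so $A_k,W_k,C_k$ is a basis of $\Z^3$ for each $k$. We denote the durations by $a_k=|A_k|$ and $w_k=|W_k|$.

\begin{lemma}\label{lem:durations}
For all $k\ge0$, we have $a_k\le w_k$ and
\begin{equation}\label{eq:durations}
8m_k\le\frac{a_{k+1}}{a_k}\le 9m_k,\qquad 80m_k\le\frac{w_{k+1}}{w_k}\le 87m_k,\qquad \frac{w_k}{a_{k+1}}\le 10^{-4}\,2^{-k-1}.
\end{equation}
Moreover, $v(A_k)\le10^{-4}$ and $v(W_k)\ge 9/10$, and the limits $v_-=\lim v(A_k)$ and $v_+=\lim v(W_k)$ exist.
\end{lemma}

\begin{proof}
Suppose that $8^k\le w_k/a_k\le 11^k$ and $|C_k|\le a_k$, as is the case for $k=0$. Since $11^k\le m_k$, the first two pairs of inequalities in \eqref{eq:durations} follow from \eqref{eq:rec}, and they imply the same assumptions for $k+1$. Also, $w_k/a_{k+1}\le 11^k/(8m_k)$, which gives the last inequality.

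Each new speed is a weighted average of old ones, so all the speeds lie in $[0,1]$ and
\[
|v(A_{k+1})-v(A_k)|\le \frac{w_k}{a_{k+1}},\qquad |v(W_{k+1})-v(W_k)|\le\frac{7m_ka_k}{w_{k+1}}\le\frac{7}{80}\,8^{-k}.
\]
It remains to sum over $k$ and use $v(A_0)=0$, $v(W_0)=1$.
\end{proof}

\begin{lemma}\label{lem:frequencies}
There are $\gamma,b\in\R$ such that the numbers $d_k=s(A_k)$, $\omega_k=-s(W_k)$, $\Lambda_k=s(C_k)$ are positive and satisfy
\begin{equation}\label{eq:scales}
(8m_k-1)d_k\le\omega_k\le 8m_kd_k,\qquad (N_k-1)\omega_k\le\Lambda_k\le N_k\omega_k,\qquad k\ge0.
\end{equation}
For these $\gamma$ and $b$, the numbers $1,\gamma,b$ are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
Solved backward, \eqref{eq:rec} gives
\begin{equation}\label{eq:backward}
d_k=\Lambda_{k+1},\qquad \omega_k=8m_kd_k-d_{k+1},\qquad \Lambda_k=N_k\omega_k-6m_kd_k-\omega_{k+1}.
\end{equation}
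Let $\mathcal K$ be the cone of triples $(d,\omega,\Lambda)$ with $\Lambda>0$ and $d,\omega\in[0,\Lambda]$. If the triple with index $k+1$ is in $\mathcal K$, then the one with index $k$ is positive, satisfies \eqref{eq:scales}, and is in $\mathcal K$. Hence the triples $(d_0,\omega_0,1)$ obtained from $\mathcal K$ in $k$ backward steps form a decreasing sequence of nonempty compact sets. We take a triple in their intersection and set $b=d_0$, $\gamma=-\omega_0-d_0$.

Suppose that $s(e)=0$ for some $e\in\Z^3\setminus\{0\}$. Computing in the coordinates $(p,s,n)$, we see that
\[
|\det(A_k,W_k,e)|\le \mathrm{const}\cdot(d_kw_k+\omega_ka_k).
\]
The right-hand side tends to $0$ by \eqref{eq:durations}, \eqref{eq:scales} and $\Lambda_{k+1}=d_k$. The determinant is an integer, so $e$ lies in the plane spanned by $A_k$ and $W_k$ for all large $k$. Two consecutive planes meet along $\R A_{k+1}$, and $s(A_{k+1})\ne0$. This is a contradiction.
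\end{proof}

From now on, $\gamma$ and $b$ are fixed. By \eqref{eq:scales} and \eqref{eq:backward},
\begin{equation}\label{eq:separation}
d_k\le10^{-4}\omega_k,\qquad \omega_{k+1}\le 10^{-4}d_k,\qquad \log(1/d_k)=O(k^2+1).
\end{equation}
The window lengths that allow the picture above to repeat forever are
\[
\ell_k^*=\sum_{j\ge k}(\omega_j-d_j).
\]
They satisfy
\begin{equation}\label{eq:lstar}
\ell^*_{k+1}=\ell_k^*+d_k-\omega_k,\qquad |\ell_k^*-\omega_k|\le d_k.
\end{equation}

\section{Constructing an analytic map from the arrow field}\label{sec:lift}

In the coordinates $(x,\sigma)$, where $\sigma=y-\gamma x$, the map \eqref{eq:G} becomes
\[
(x,\sigma)\mapsto(f(x,\sigma),\sigma+b),\qquad f(x,\sigma)=x+\varphi(x,\gamma x+\sigma).
\]
For $e=(p,q,n)\in\Z^3$, let $F_e$ be $G^n$ followed by the translation by $-(p,q)$. This defines an action of $\Z^3$, and in the new coordinates
\[
F_e(x,\sigma)=(f_e(x,\sigma),\sigma+s(e)),\qquad \partial_xf_e>0.
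\]
We call the pair $(e,\sigma)$ a \emph{step}. It \emph{starts} at $\sigma$ and \emph{ends} at $\sigma+s(e)$. A \emph{word} $e_1e_2\dots e_j$ with a given start is a sequence of steps, performed from left to right, each starting where the previous one ends. The resulting map depends only on $e_1+\dots+e_j$, so we are free to reorder the letters.

Let
\[
X=[-\tfrac14,\tfrac14],\qquad Y=[\tfrac14,\tfrac34].
\]
Our maps will contract on $X$ and expand on $Y$. To treat both properties at once, we use the \emph{reversed action}
\[
\bar F_e=\iota\circ F_{-e}\circ\iota,\qquad \iota(x,\sigma)=(\tfrac12-x,-\sigma).
\]
It has the same form, with the same shifts $s(e)$, and $x\mapsto\frac12-x$ exchanges $X$ and $Y$. The step $(e,\sigma)$ corresponds to the step $(e,-\sigma-s(e))$ of the reversed action.

For a small $\kappa>0$, we set $w_{-1}=0$ and
\[
\beta_k=\kappa^{a_k/20},\qquad K_k=\kappa^{-6w_{k-1}},\qquad \lambda_k=1-4\sum_{j<k}\frac{w_j}{a_{j+1}}\in[\tfrac12,1].
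\]
Since $a_k$ grows at least exponentially, \eqref{eq:durations} and \eqref{eq:separation} show that for all sufficiently small~$\kappa$,
\begin{equation}\label{eq:kappa}
\beta_k\le \tfrac12d_{k+2},\qquad \beta_kK_k\le\kappa^{1/40}\le\tfrac18,\qquad k\ge0.
\end{equation}
All our maps will satisfy the crude bounds
\begin{equation}\label{eq:crude}
\partial_xf+|\partial_\sigma f|\le\kappa^{-3},\qquad \partial_xf^{-1}+|\partial_\sigma f^{-1}|\le\kappa^{-3},
\end{equation}
where the inverse is taken in $x$.

A step $(e,\sigma)$ is \emph{exact} if $f_e(X,\sigma)\subset X$. It is \emph{$k$-good} if it is exact and
\[
\partial_xf_e(x,\sigma)\le\kappa^{\lambda_k|e|},\qquad|\partial_\sigma f_e(x,\sigma)|\le K_k,\qquad x\in X.
\]
It is \emph{$k$-good backward} if the corresponding step of the reversed action is $k$-good. This means that $f_e^{-1}$ maps $Y$ into $Y$ and obeys the same two bounds on $Y$.

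Let $\Lc_k,\Rc_k$ be real functions on $X\times Y$. We associate to them
\begin{gather*}
L_k=\Lc_k(0,\tfrac12),\qquad R_k=\Rc_k(0,\tfrac12),\qquad J_k=[L_k,R_k],\qquad \ell_k=R_k-L_k,\\
I_k=\big\{\sigma:\ |\sigma-\tfrac12(L_k+R_k+d_k)|\le\tfrac23\Lambda_k\big\}.
\end{gather*}
A step with $e\in\{A_k,W_k,C_k\}$ is \emph{admissible} if it starts and ends in $I_k$. The \emph{margin} of $(A_k,\sigma)$ is $\dist(\sigma,\R\setminus J_k)$, and the margin of $(W_k,\sigma)$ is $\dist(\sigma,J_k)$.

\begin{definition}\label{def:level}
We say that the action \emph{has level $k$} if there are functions $\Lc_k,\Rc_k$ with $0<\ell_k\le2\omega_k$ such that the following holds for admissible steps.
\begin{enumerate}[(L1)]
\item The functions $\Lc_k,\Rc_k$ are $\beta_k$-Lipschitz for the distance $|x-x'|+|u-u'|$, and for all $(x,u)\in X\times Y$,
\[
f_{A_k}(x,\sigma)<u\quad\Longleftrightarrow\quad\Lc_k(x,u)<\sigma<\Rc_k(x,u).
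\]
\item $f_{A_k}(-\frac14,\sigma)\ge-\frac14$,\quad $f_{W_k}(\frac14,\sigma)\le\frac14$,\quad $f_{W_k}(\frac34,\sigma)\ge-\frac14$.
\item If the margin of $(W_k,\sigma)$ is at least $\beta_k$, then $f_{W_k}(-\frac14,\sigma)\ge-\frac14$.
\item The $A_k$- and $W_k$-steps with margin at least $d_{k+1}$, and all $C_k$-steps, are $k$-good.
\end{enumerate}
We also require (L1)--(L4) for the reversed action, with the functions
\begin{equation}\label{eq:mirror}
\bar\Lc_k(x,u)=-d_k-\Rc_k(\tfrac12-u,\tfrac12-x),\qquad \bar\Rc_k(x,u)=-d_k-\Lc_k(\tfrac12-u,\tfrac12-x).
\end{equation}
\end{definition}

Condition (L1) says that the choice between the two arrows is sharp up to $\beta_k$. It gives $|\Lc_k-L_k|\le\beta_k/2$ and $|\Rc_k-R_k|\le\beta_k/2$. Together with (L2) and (L3), this implies that
\begin{equation}\label{eq:exact}
\text{admissible $A_k$- and $W_k$-steps with margin at least $\beta_k$ are exact.}
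\end{equation}

Let us spell out the requirements on the reversed action. Its window is $-d_k-J_k$, and admissible steps correspond to admissible steps. Condition (L1) and the last two inequalities in (L2) are equivalent to their reversed versions. The first inequality in (L2) becomes
\begin{equation}\label{eq:L2rev}
f_{A_k}(\tfrac34,\sigma)\ge\tfrac34.
\end{equation}
The margin of an $A_k$-step is unchanged. The margin of a $W_k$-step ending at $\tau$ becomes $\dist(\tau-d_k,J_k)$, and we call this its \emph{backward margin}. Thus the reversed (L3) says that $f_{W_k}(\frac34,\sigma)\ge\frac34$ if the backward margin is at least $\beta_k$.

\medskip

Now we build the maps. Let $S$ be the increasing analytic diffeomorphism of $\R$ defined by $\tan\pi S(x)=\kappa\tan\pi x$ and $S(0)=0$. It is close to a staircase with jumps at $\frac12+\Z$, see Lemma~\ref{lem:S}. Let $h(y)=\frac12\sin^2\pi y$. For $t\in T=[\ell_0^*-2d_1,\ell_0^*+2d_1]$, we set
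\begin{equation}\label{eq:model}
\begin{gathered}
H_{t,\sigma}(x)=x+\tfrac12+h(\gamma x+\sigma)-h(t/2),\\
f^0_t(\cdot,\sigma)=S\circ H_{t,\sigma}\circ S,\qquad \varphi^0_t(x,y)=f_t^0(x,y-\gamma x)-x.
\end{gathered}
\end{equation}
Since $f^0_t(x+1,\sigma)=f^0_t(x,\sigma+\gamma)+1$ and $f^0_t(x,\sigma+1)=f^0_t(x,\sigma)$, the function $\varphi_t^0$ is $\Z^2$-periodic. It is also real-analytic. Note that $|\gamma|$ and $t$ are less than $10^{-5}$, so $\frac12\le H'_{t,\sigma}\le2$.

\begin{lemma}\label{lem:base}
For every sufficiently small $\kappa$, there is $\delta>0$ with the following property. Let $t\mapsto\varphi_t$ be a continuous map from $T$ to $C^1(\T^2)$ with $\|\varphi_t-\varphi_t^0\|_{C^1}\le\delta$ for all $t$. Then each $\varphi_t$ satisfies \eqref{eq:diffeo} and \eqref{eq:crude}, and its action has level $0$. The functions $\Lc_0,\Rc_0$ are jointly continuous in $(x,u,t)$, and $|\ell_0-t|\le d_1$.
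\end{lemma}

\begin{proof}
We first consider $f=f_t^0$ and $H=H_{t,\sigma}$, for $|\sigma|\le\frac34$. Here $f_{A_0}=f$, $f_{W_0}=f-1$, and $f_{C_0}(x,\sigma)=x$. We use Lemma~\ref{lem:S} throughout. The constant $c>0$ and the constants in $O(\cdot)$ do not depend on $\kappa$. The bounds \eqref{eq:crude} hold strictly, since their left-hand sides are $O(\kappa^{-2})$.

The function $\Delta(\sigma)=h(\sigma)-h(t/2)$ takes values in $[-\frac1{10},\frac12]$. It is negative exactly on $(-t/2,t/2)$, and $|\Delta(\sigma)|\ge c\dist(\sigma,\{\pm t/2\})$. We have
\begin{equation}\label{eq:landing}
H(S(x))=\tfrac12+\Delta(\sigma)+O(\kappa),\qquad x\in X.
\end{equation}

For $(x,u)\in X\times Y$, the inequality $f(x,\sigma)<u$ is equivalent to
\[
h(\sigma+\gamma S(x))<h(t/2)+\big(S^{-1}(u)-\tfrac12\big)-S(x).
\]
The functions $S(x)$ and $S^{-1}(u)-\frac12$ are $O(\kappa)$ together with their derivatives. So $\sigma\mapsto f(x,\sigma)-u$ has exactly two zeros, both simple, and is negative between them. The zeros have derivatives $O(\kappa)$ in $x$ and $u$, and they equal $\pm t/2$ at $(x,u)=(0,\frac12)$. This gives (L1) with $J_0=[-t/2,t/2]$.

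By \eqref{eq:landing}, $0<f<1+O(\kappa)$ on $X$. Also,
\begin{equation}\label{eq:shift}
f(\tfrac34,\sigma)=f(-\tfrac14,\sigma+\gamma)+1,
\end{equation}
which exceeds $1$. This gives (L2) and \eqref{eq:L2rev}. If $\dist(\sigma,J_0)\ge\beta_0/2$, then \eqref{eq:landing} and $\beta_0=\kappa^{1/20}$ imply $H(S(-\frac14))>\frac12+\kappa$, so $f(-\frac14,\sigma)>\frac34$. This gives (L3). Its reversed version follows from \eqref{eq:shift}, because $\sigma+\gamma=\sigma-\omega_0-d_0$.

Consider an $A_0$- or $W_0$-step with margin at least $d_1/2$. By \eqref{eq:landing}, $H(S(X))$ stays away from $\frac12+\Z$, uniformly in $\kappa$. So on $X$, the map of this step is $O(\kappa)$, its $x$-derivative is $O(\kappa^2)$, and its $\sigma$-derivative is $O(\kappa)$. This gives (L4).

For the reversed (L4), let $u\in Y$. For an $A_0$-step with margin at least $d_1/2$, we have $H(0)\le\frac12-cd_1/2$ and $H(\frac12)\ge\frac9{10}$, while $S^{-1}(u)=\frac12+O(\kappa)$. For a $W_0$-step with backward margin at least $d_1/2$, we have $H(\frac14)\le\frac54$ and $H(1)\ge\frac32+cd_1/2$, while $S^{-1}(u+1)=\frac32+O(\kappa)$. In both cases, the preimage of the latter point under $H$ lies in $(0,1)$ and stays away from the endpoints, uniformly in $\kappa$. So the inverse map of the step is $\frac12+O(\kappa)$ on $Y$, with derivatives $O(\kappa^2)$ in $u$ and $O(\kappa)$ in $\sigma$.

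We now fix $\kappa$. All the required inequalities have been verified strictly, on compact sets, for a larger range of $\sigma$ than $I_0$ and for halved margins. Hence they survive small $C^1$-perturbations. By the implicit function theorem, so do the two simple zeros and the bounds on their derivatives, and the zeros depend continuously on $t$. The $C_0$-steps are $0$-good for every $\varphi$.
\end{proof}

From now on, we fix $\kappa$ so small that \eqref{eq:kappa} and Lemma~\ref{lem:base} hold.

\section{Corridors of the next level}\label{sec:step}

\begin{theorem}\label{th:step}
Suppose that \eqref{eq:crude} holds, the action has level $k$, and $|\ell_k-\ell_k^*|\le d_{k+1}$. Then the action has level $k+1$, and
\begin{equation}\label{eq:defect}
\big|(\ell_{k+1}-\ell_{k+1}^*)-(\ell_k-\ell_k^*)\big|\le\beta_k.
\end{equation}
If $\varphi$ and $\Lc_k,\Rc_k$ depend continuously on a parameter, then so do $\Lc_{k+1},\Rc_{k+1}$.
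\end{theorem}

\begin{proof}
We omit the index $k$, write $+$ for $k+1$ and $++$ for $k+2$, and say ``good'' for ``$k$-good''. Let $o$ be the midpoint of $J$. The arrow field predicts a new window with endpoints
\[
\hat L=L+\omega-4md,\qquad \hat R=R-(4m-1)d.
\]
Its length is $\hat\ell=\ell+d-\omega$, and its midpoint is $\hat o=o+(d-d_+)/2$. By \eqref{eq:lstar}, $\hat\ell-\ell_+^*=\ell-\ell^*$, so $|\hat\ell-\omega_+|\le2d_+$. Using \eqref{eq:backward} and \eqref{eq:separation}, we obtain
\begin{equation}\label{eq:sizes}
100d_+\le\hat\ell\le d/100,\qquad|\ell-8md|\le3d.
\end{equation}
All the words below start at a point
\[
\sigma\in\hat I=[\hat o-0.7d,\ \hat o+0.7d].
\]

The hypotheses are invariant under reversal. The new functions will be the endpoints of the set $\{\sigma\in\hat I: f_{A_+}(x,\sigma)<u\}$, and the interval $\hat I$ of the reversed action is $-d_+-\hat I$. So the new functions of the two actions are automatically related by \eqref{eq:mirror}, and it suffices to verify (L1)--(L4) for the action itself.

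\smallskip
\emph{Step 1: two kinds of words.}
We say that a phase is \emph{near $i$} if it is within $5d$ of $o+imd$. Then $\sigma$ is within $2d$ of $o$, and the endpoints of $J$ are near $\pm4$. Since $m\ge10^4$, phases near $\pm3$ lie in $J$, phases near $\pm5$ lie outside $J$, and all of them are at distance at least $md/2$ from the endpoints.

In the word $A^{4m}WA^j$, $j\in\{2m,4m\}$, we call the $A$-steps immediately before and after $W$ the \emph{exit} and the \emph{entrance}. They start, respectively, at
\begin{equation}\label{eq:gates}
R-(\hat R-\sigma)\qquad\text{and}\qquad L+(\sigma-\hat L).
\end{equation}
Both $|\hat R-\sigma|$ and $|\sigma-\hat L|$ are less than $3d/4$. So every other $A$-step has margin at least $d/4$, and both margins of the $W$-step are at least $d/4$. All the steps are admissible. By (L4), all of them except the exit and the entrance are good and good backward.

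The second word is the \emph{loop}
\[
\Omega=W^{N/2}\,C\,W^{N/2}.
\]
By \eqref{eq:backward}, it shifts the phase by $\Lambda-N\omega=-6md-\omega_+$. Suppose that it starts within $3d$ of $o+imd$, where $i\in\{3,4,6\}$. Then it stays within $(N/2+1)\omega<0.6\Lambda$ of $o$, so its steps are admissible, and it ends near $i-6$. Its second step starts near $i-8$. The later $W$-steps of its first half start near $i-16$ or further to the left. Those of its second half start near $i+2$ or further to the right. Therefore all steps of $\Omega$ except possibly the first two are good. For $i=3$, the second one is good too.

\smallskip
\emph{Step 2: proof of \textup{(L1)}.}
Let $j\in\{2m,4m\}$, let $(x,u)\in X\times Y$, and let $g_j$ be the map of the word $A^{4m}WA^j$. In particular, $g_{4m}=f_{A_+}$.

Suppose first that $\sigma\le\hat o+\hat\ell/4$. By \eqref{eq:gates} and \eqref{eq:sizes}, the exit has margin at least $\hat\ell/4\ge d_+$, so it is good. Let $\xi=\xi(x,\sigma)\in X$ be the image of $x$ under the steps before the entrance. Let $\eta=\eta_j(u,\sigma)\in Y$ be the preimage of $u$ under the steps after the entrance. By Lemma~\ref{lem:words},
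\begin{equation}\label{eq:xieta}
|\partial_\sigma\xi|,\ |\partial_\sigma\eta|\le2K,\qquad \partial_x\xi,\ \partial_u\eta\le\kappa^{(2m-1)a/2}\le\beta_+,
\end{equation}
where we used $a_+\le9ma$. We apply (L1) to the entrance, which starts far to the left of $R$. This shows that $g_j(x,\sigma)<u$ if and only if
\[
\Phi(\sigma):=\sigma-\hat L-\big(\Lc(\xi,\eta)-L\big)>0.
\]
By \eqref{eq:xieta} and \eqref{eq:kappa}, the term $\Lc(\xi,\eta)$ is Lipschitz in $\sigma$ with constant $4\beta K\le\frac12$. Hence $\Phi$ increases at rate at least $\frac12$. Since $|\Lc-L|\le\beta/2$, it has a unique zero $\Lc^{j}(x,u)$, and this zero lies within $\beta/2$ of $\hat L$. By \eqref{eq:xieta}, the function $\Lc^j$ is Lipschitz with constant $2\beta\beta_+\le\beta_+$.

Suppose now that $\sigma\ge\hat o-\hat\ell/4$. Then the entrance has margin at least $d_+$, so it is good backward. We define $\xi$ as the image of $x$ under the steps before the exit, and $\eta$ as the preimage of $u$ under the steps after the exit. The bounds \eqref{eq:xieta} hold again. By (L1) for the exit, $g_j(x,\sigma)<u$ if and only if $\sigma-\hat R<\Rc(\xi,\eta)-R$. As above, this means that $\sigma<\Rc^j(x,u)$, where $\Rc^j$ is $\beta_+$-Lipschitz and lies within $\beta/2$ of $\hat R$.

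Combining the two cases, we obtain
\begin{equation}\label{eq:gj}
g_j(x,\sigma)<u\quad\Longleftrightarrow\quad\Lc^j(x,u)<\sigma<\Rc^j(x,u),\qquad\sigma\in\hat I.
\end{equation}
We set $\Lc_+=\Lc^{4m}$ and $\Rc_+=\Rc^{4m}$. Then
\begin{equation}\label{eq:newends}
|L_+-\hat L|\le\beta/2,\qquad|R_+-\hat R|\le\beta/2.
\end{equation}
This implies \eqref{eq:defect} and $0<\ell_+\le2\omega_+$. Since $\Lambda_+=d$, it also implies $I_+\subset\hat I$, so (L1) follows from \eqref{eq:gj}. Continuity in a parameter holds because the new functions are the unique zeros of continuous, strictly monotone functions.

We will need one more observation. In both cases, the last $2m$ steps of $A^{4m}WA^{4m}$ are good backward, so $\eta_{4m}(\frac12,\sigma)=\eta_{2m}(u',\sigma)$ for some $u'\in Y$ depending on $\sigma$. Taking $\sigma=L_+$ and $\sigma=R_+$, we see that $L_+$ is a value of $\Lc^{2m}$ and $R_+$ is a value of $\Rc^{2m}$. These functions oscillate by at most $\beta_+$. Hence \eqref{eq:gj} gives
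\begin{equation}\label{eq:escape}
g_{2m}(-\tfrac14,\sigma)\ge\tfrac34\qquad\text{if }\sigma\in\hat I\text{ and }\dist(\sigma,J_+)\ge\beta_+.
\end{equation}

\smallskip
\emph{Step 3: proof of \textup{(L2)}.}
We write $A_+$ as $A^{5m}WA^{3m}$. The $W$-step starts near $5$. By (L2) and (L3), every step preserves the inequality $x\ge-\frac14$.

We write $W_+$ as $A^{3m}\Omega A^{3m}$. Here all steps except the first step of $\Omega$ are good, and hence exact. By (L2), that step also preserves the inequality $x\le\frac14$, so $f_{W_+}(\frac14,\sigma)\le\frac14$. Next, start the same word from $x=\frac34$. By \eqref{eq:L2rev}, the inequality $x\ge\frac34$ survives the first $3m$ steps. By (L2), the first step of $\Omega$ turns it into $x\ge-\frac14$, and the remaining steps preserve this.

\smallskip
\emph{Step 4: proof of \textup{(L3)}.}
Let $\dist(\sigma,J_+)\ge\beta_+$. We write $W_+$ as $A^{6m}\Omega$ and start from $x=-\frac14$. The first $6m+1$ letters form the word $A^{6m}W$, whose map is $g_{2m}$. By \eqref{eq:escape}, after them we have $x\ge\frac34$. By (L2), the second step of $\Omega$ leads to $x\ge-\frac14$. The remaining steps are exact and preserve this inequality.

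\smallskip
\emph{Step 5: proof of \textup{(L4)}.}
A $C_+$-step is an $A$-step starting near $0$. It is $k$-good, and hence $(k+1)$-good. For an $A_+$- or $W_+$-step with margin at least $d_{++}$, it suffices by Lemma~\ref{lem:words} to find a word in which all steps are exact and at most one is not good. By \eqref{eq:newends} and \eqref{eq:kappa}, the point $\sigma$ is at distance at least $d_{++}-\beta/2\ge\beta$ from both $\hat L$ and $\hat R$. There are three cases.

If $\hat L<\sigma<\hat R$, we write $A_+$ as $A^{4m}WA^{4m}$. By \eqref{eq:gates}, the margins of the exit and the entrance are at least $\beta$ and add up to $\hat\ell$. So both steps are exact by \eqref{eq:exact}, and at least one of them is good.

If $\sigma<\hat L$, we write $W_+$ as $A^{4m}\Omega A^{2m}$. The last $A$-step before $\Omega$ has margin $\hat R-\sigma\ge\hat\ell$, and the first step of $\Omega$ has margin at least $d/4$. The second step of $\Omega$ has margin $\hat L-\sigma\ge\beta$, so it is exact. All the other steps are good by Step 1.

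If $\sigma>\hat R$, we write $W_+$ as $A^{4m-1}\Omega A^{2m+1}$. The first step of $\Omega$ has margin $\sigma-\hat R\ge\beta$, so it is exact. The second one starts at $L+(\sigma-\hat L)-d\le L-d/4$, so it is good. All the other steps are good by Step 1. The proof is complete.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Let $(\varphi_t)_{t\in T}$ be any family as in Lemma~\ref{lem:base}. We can take it to consist of trigonometric polynomials. Indeed, the Fej\'er means of $\varphi_t^0$ depend continuously on $t$ and converge to $\varphi_t^0$ in $C^1$, uniformly in $t$.

\begin{lemma}\label{lem:parameter}
There is $t\in T$ for which the action has level $k$ for every $k\ge0$.
\end{lemma}

\begin{proof}
We construct nested compact intervals $T_k\subset T$ such that the action has level $k$ for $t\in T_k$, the functions $\Lc_k,\Rc_k$ are continuous in $(x,u,t)$, and $\ell_k-\ell_k^*$ maps $T_k$ onto $[-d_{k+1},d_{k+1}]$.

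By Lemma~\ref{lem:base}, the continuous function $\ell_0-\ell_0^*$ is at most $-d_1$ at one end of $T$ and at least $d_1$ at the other. This gives $T_0$. Given $T_k$, Theorem~\ref{th:step} applies to all $t\in T_k$. By \eqref{eq:defect} and $d_{k+1}-\beta_k\ge d_{k+2}$, the range of the continuous function $\ell_{k+1}-\ell_{k+1}^*$ on $T_k$ contains $[-d_{k+2},d_{k+2}]$. This gives $T_{k+1}$. Any $t\in\bigcap_kT_k$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:orbits}]
Let $\varphi=\varphi_t$, where $t$ is given by Lemma~\ref{lem:parameter}, and let $G^n(x,y)=(x_n,y_n)$. Since $y_n-y=\gamma(x_n-x)+bn$, we only have to study $x_n$.

We first show that for each $k\ge1$ there is a constant $D_k$ such that for all initial points and all $n\ge0$,
\begin{equation}\label{eq:bounds}
v(A_k)\,n-D_k\le x_n-x\le v(W_k)\,n+D_k.
\end{equation}
An integer translation replaces $(x,\sigma)$ by $(x-p,\sigma+\gamma p-q)$ and does not change $x_n-x$. Since $\gamma$ is irrational, we may assume that $\sigma\in J_k$, that $|x|$ is bounded by a constant depending only on $k$, and that $x$ has whichever sign we prefer.

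For the lower bound, let $x\ge0$. We form an infinite word by using $A_k$ when the phase is at most $R_k+d_k$, and $W_k$ otherwise. Its steps are admissible, and by (L2) and (L3) they preserve the inequality $x\ge-\frac14$. So if $e$ is the sum of an initial part of this word, then
\[
x_{|e|}\ge p(e)-\tfrac14\ge v(A_k)|e|-\tfrac14.
\]
For the upper bound, let $x\le0$. We use $W_k$ when the phase is at least $(L_k+R_k-\Lambda_k)/2$, and $C_k$ otherwise. These steps are admissible, and by (L2) and (L4) they preserve the inequality $x\le\frac14$. Since $v(C_k)=v(A_{k-1})\le v(W_k)$, we obtain $x_{|e|}\le v(W_k)|e|+\frac14$. In both words the letters have bounded duration, and $\varphi$ is bounded, so \eqref{eq:bounds} follows. Letting $k\to\infty$, we see that $\rho(G)$ is contained in the segment on the right-hand side of \eqref{eq:segment}.

Now let $U_k^-$ be the set of all $\sigma\in\R$ such that $(A_k,\sigma+\gamma p-q)$ has margin greater than $\beta_k$ for some integers $q$ and $p\in[\sqrt{a_k},2\sqrt{a_k}]$. Let $U_k^+$ be the set of all $\sigma$ such that $\sigma+\gamma p-q\in(R_k+\omega_k,R_k+2\omega_k)$ for some integers $q$ and $p\in[-2\sqrt{w_k},-\sqrt{w_k}]$. These sets are open and nonempty. Since $\gamma$ is irrational and the ranges of $p$ grow, each union $\bigcup_{k\ge j}U_k^\pm$ is dense. By Baire's theorem, the phases belonging to infinitely many $U_k^-$ and infinitely many $U_k^+$ form a dense $G_\delta$ set $U$.

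Let $y-\gamma x=\sigma\in U$. If $\sigma\in U_k^-$ and $k$ is large, then $x-p\le0$, and \eqref{eq:exact} gives
\[
x_{a_k}\le p(A_k)+2\sqrt{a_k}+\tfrac14.
\]
If $\sigma\in U_k^+$ and $k$ is large, then in the same way
\[
x_{w_k}\ge p(W_k)-2\sqrt{w_k}-\tfrac14.
\]
Together with \eqref{eq:bounds} and Lemma~\ref{lem:durations}, this shows that
\[
\liminf_{n\to\infty}\frac{x_n}{n}=v_-,\qquad\limsup_{n\to\infty}\frac{x_n}{n}=v_+.
\]
Consecutive terms of $x_n/n$ differ by $O(1/n)$, so every point of $[v_-,v_+]$ is a partial limit. This proves \eqref{eq:segment} and Theorem~\ref{th:orbits}. The remaining claims of Theorem~\ref{th:main} are contained in Lemmas~\ref{lem:durations} and~\ref{lem:frequencies}.
\end{proof}

\section{Appendix}\label{sec:appendix}

We record the elementary estimates used above.

\begin{lemma}\label{lem:S}
Let $0<\kappa<1/4$. The map $S$ satisfies $S(x+1)=S(x)+1$, $S^{-1}(u)=\frac12+S(u-\frac12)$, and $\kappa\le S'\le\kappa^{-1}$. If $|x|\le\frac12-\kappa$, then $|S(x)|<\frac14$. For every fixed $r>0$, both $S$ and $S'$ are $O(\kappa)$ on $[-\frac12+r,\frac12-r]$.
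\end{lemma}

\begin{proof}
The identities follow from the definition of $S$. The bounds follow from
\[
S'(x)=\frac{\kappa}{\cos^2\pi x+\kappa^2\sin^2\pi x}\qquad\text{and}\qquad\kappa\cot\pi\kappa\le\frac1\pi<1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:words}
Assume \eqref{eq:crude} and \eqref{eq:kappa}. Consider a word in the letters $A_k,W_k,C_k$ with sum $e$ and start $\sigma$.
\begin{enumerate}[1)]
\item If all its steps are $k$-good, then $(e,\sigma)$ is exact, and $\partial_xf_e\le\kappa^{\lambda_k|e|}$ and $|\partial_\sigma f_e|\le2K_k$ on $X$. If all its steps are $k$-good backward, then the same holds for $f_e^{-1}$ on $Y$.
\item If all its steps are exact, at most one of them is not $k$-good, and $|e|\ge a_{k+1}$, then $(e,\sigma)$ is $(k+1)$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
If a map $g$ is followed by a map $\tilde g$, then the $x$-derivatives multiply, and the $\sigma$-derivative of the composition is $\partial_\sigma\tilde g+\partial_x\tilde g\,\partial_\sigma g$. The letter $C_0$ does not move $x$ and can be ignored. Every other $k$-good step has $x$-derivative at most $\kappa^{1/2}\le\frac12$. Summing a geometric series, we obtain the first claim of 1). The second claim is the first one for the reversed action.

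For 2), note that the exceptional step has duration at most $w_k$. By \eqref{eq:crude} and the same chain rule, both derivatives of its map are bounded by $\kappa^{-3w_k}$. We apply 1) to the parts of the word before and after it. This gives, on $X$,
\[
\partial_xf_e\le\kappa^{\lambda_k|e|-4w_k}\le\kappa^{\lambda_{k+1}|e|},\qquad
|\partial_\sigma f_e|\le2K_k+\kappa^{-3w_k}(1+2K_k)\le5K_k\kappa^{-3w_k}.
\]
The last expression is at most $K_{k+1}$, because $w_k\ge2w_{k-1}+1$.
\end{proof}

\end{document}
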